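\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\newtheorem{setup}[lemma]{Setup}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SV}{SV}
\DeclareMathOperator{\genus}{genus}

\begin{document}

\title[The spectrum of simplicial volume]{A Higman embedding theorem for bounded cohomology and the spectrum of simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the set of simplicial volumes of oriented closed manifolds in every dimension at least four: it consists exactly of the non-negative right-computable real numbers. This answers a question of Heuer and L\"oh. All values are attained with a single fundamental group, and in every oriented bordism class. We also show that the same numbers are exactly the stable commutator lengths in finitely presented groups. The main tool is a version of Higman's embedding theorem: there is a finitely presented group containing every recursively presented group in such a way that bounded alternating cocycles of degree at least three extend with no increase in norm.
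\end{abstract}

\maketitle

\section{Introduction}

Bounded cohomology classes are easily destroyed by enlarging the group. They disappear when $G$ is embedded in the wreath product $G\wr\Z$, by a theorem of Monod \cite{Monod}. Campagnolo, Fournier-Facio, Lodha and Moraschini showed that the same happens in any overgroup with commuting cyclic conjugates \cite{CFFLM}. There is even a finitely presented boundedly acyclic group containing all finitely presented groups \cite{FFLM}.

Embeddings that \emph{preserve} bounded classes are scarcer. Apart from retracts, the main examples are vertex groups in graphs of groups with amenable edge groups \cite{Gromov,BBFIPP} and, for exact classes, hyperbolically embedded subgroups \cite{FPS}. This scarcity is an obstacle in realisation problems. Direct limits give a lot of freedom to prescribe invariants, but closed manifolds have finitely presented fundamental groups, and Higman's embedding theorem \cite{Higman} comes with no control on bounded cohomology. Our aim is to supply this control, in the following strong form.

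\begin{defi}[taut subgroup]\label{def:taut}
Let $n\geq2$. A subgroup $G\leq\Gamma$ is \emph{$n$-taut} if, for every $m\geq n$ and every Banach $\Gamma$-module $E$, each bounded alternating $G$-invariant cocycle $G^{m+1}\to E$ extends to an alternating $\Gamma$-invariant cocycle $\Gamma^{m+1}\to E$ of the same norm.
\end{defi}

For such a subgroup and $m\geq n$, the restriction $H^m_b(\Gamma;E)\to H^m_b(G;E)$ is onto, and $H_m(G;\R)\to H_m(\Gamma;\R)$ preserves the $\ell^1$-seminorm (Lemma~\ref{lem:isometric}). In the next statement, recursively presented groups need not be finitely generated.

\begin{thm}[Main Theorem]\label{thm:main}
There is a finitely presented group that contains a $3$-taut copy of every recursively presented group.
\end{thm}

The number $3$ is optimal (Remark~\ref{rem:optimal}). We now describe the two realisation problems that motivate the theorem.

\subsection{Simplicial volume}

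The \emph{simplicial volume} $\|M\|$ of an oriented closed connected manifold $M$ is the $\ell^1$-seminorm of its real fundamental class \cite{Gromov}. Let $\SV(d)\subset\R_{\geq0}$ be the set of its values in dimension $d$. One has $\SV(2)=\{0,4,8,\dots\}$, and geometrisation describes $\SV(3)$ in terms of hyperbolic volumes \cite{Soma}.

In higher dimensions, Heuer and L\"oh proved that $\SV(d)$ is dense in $\R_{\geq0}$ for $d\geq4$, and that $\SV(4)$ contains all non-negative rationals \cite{HL1} as well as some transcendental numbers \cite{HL2}. Fournier-Facio and Lodha found algebraic irrational values \cite{FFL}. There is one known constraint. A real number $r$ is \emph{right-computable} if the set $\{q\in\Q : q>r\}$ is recursively enumerable, and every simplicial volume has this property \cite{HL2}. Heuer and L\"oh asked whether there is any further constraint. There is none.

\begin{thm}[spectrum of simplicial volume]\label{thm:sv}
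For every $d\geq4$,
\[
\SV(d)=\{r\in\R_{\geq0} : r\text{ is right-computable}\}.
\]
More precisely, there is a finitely presented group $\Gamma$ with the following property. For every $d\geq4$ and every right-computable $r\geq0$, each oriented bordism class in dimension $d$ contains a closed connected smooth manifold $N$ with $\pi_1(N)\cong\Gamma$ and $\|N\|=r$.
\end{thm}

Thus $\SV(d)$ does not depend on $d\geq4$. It contains $\pi$, $e$ and all positive algebraic numbers. Moreover, in each of these dimensions there is a manifold whose simplicial volume cannot be approximated to prescribed accuracy by any algorithm.

\subsection{Stable commutator length}

The parallel question for stable commutator length asks which values occur in finitely presented groups \cite[Chapter 5]{Calegari}. Transcendental values were found by Zhuang \cite{Zhuang}, and algebraic irrational ones in \cite{FFL}. Heuer showed that the values in \emph{recursively} presented groups are the non-negative right-computable numbers, leaving the finitely presented case open \cite{Heuer}. This is a problem in degree $2$, where Theorem~\ref{thm:main} does not apply, but a variation of its proof settles it.

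\begin{thm}[spectrum of stable commutator length]\label{thm:scl}
There is a finitely presented group $\Gamma$ such that the values of $\scl_\Gamma$ on $[\Gamma,\Gamma]$ are exactly the non-negative right-computable numbers. Hence these numbers form the spectrum of stable commutator length on finitely presented groups.
\end{thm}

\subsection{Methods}

Two alternating $n$-cocycles, defined on sets that share at most $n$ points, have a common extension whose norm is the larger of the two norms. This is the dual form of an additivity result for fillings of cycles due to Doyle, Ellison and Wang \cite{DEW}, and we use their argument with two retractions. We make the extension canonical for arbitrary trees of sets. It follows that a subgroup fixing up to $n$ given points can be enlarged at will without affecting cocycles of degree $n$. The case of one point is essentially the barycentre construction of \cite{BBFIPP}.

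For $n=3$ this is enough freedom to reach a finite presentation. After taking a free product with a free group, any group becomes the colimit of a triangle of groups, as in Brown's description of groups acting on simply connected complexes \cite{Brown84}. We enlarge the edge groups to finitely generated groups, and then the vertex groups to finitely presented groups. Higman's theorem is applied only to the vertex groups, which the cocycles do not see.

It remains to prescribe seminorms in recursively presented groups. Here we start from the displacement phenomenon behind \cite{Kotschick,Monod,CFFLM}: room for many commuting conjugates makes homology classes cheap. We build towers of finite wreath products that offer only a prescribed fraction of extra room at each step. The seminorm then decreases by prescribed rational factors. For the computation to be exact, homology in lower degrees must first be killed, which we do by gluing in acyclic groups in the manner of Kan and Thurston \cite{KT}.

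\subsection*{Plan of the paper}

Section~\ref{sec:prelim} fixes notation and recalls what we need about computability. Section~\ref{sec:gluing} contains the gluing construction, and Section~\ref{sec:embedding} the proof of Theorem~\ref{thm:main}. The towers of wreath products are built in Section~\ref{sec:wreath}. Theorems~\ref{thm:sv} and~\ref{thm:scl} are proved in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bounded cocycles on sets}

All groups are discrete; our reference for bounded cohomology is \cite{Frigerio}. Let $X$ be a set and $E$ a Banach space. From now on, an \emph{$m$-cocycle on $X$} means a bounded alternating function $c\colon X^{m+1}\to E$ with $\delta c=0$, where $\delta$ is the simplicial coboundary. Its norm $\|c\|$ is the supremum norm. Since $c$ is alternating, it vanishes on tuples with a repeated entry. If a group acts on $X$, and on $E$ by linear isometries, then it acts on cocycles by
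\[
(\gamma\cdot c)(x_0,\dots,x_m)=\gamma\, c(\gamma^{-1}x_0,\dots,\gamma^{-1}x_m).
\]

Alternating cochains compute $H_b^\bullet(G;E)$ isometrically \cite[Chapter 4]{Frigerio}. By duality \cite[Chapter 6]{Frigerio}, the $\ell^1$-seminorm of $\alpha\in H_m(G;\R)$ is therefore
\begin{equation}\label{eq:duality}
\|\alpha\|_1=\sup_c\,\langle c,\alpha\rangle,
\end{equation}
where $c$ runs over the real invariant $m$-cocycles on $G$ with $\|c\|\leq1$. The seminorm of an integral class is that of its real image.

\begin{defi}[taut extension of an action]
Let $\Lambda\leq\Lambda'$, let $X'$ be a $\Lambda'$-set and let $X\subset X'$ be $\Lambda$-invariant. We call $(\Lambda',X')$ an \emph{$n$-taut extension} of $(\Lambda,X)$ if, for every $m\geq n$ and every Banach $\Lambda'$-module $E$, each $\Lambda$-invariant $m$-cocycle on $X$ with values in $E$ extends to a $\Lambda'$-invariant $m$-cocycle on $X'$ of the same norm.
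\end{defi}

This relation is transitive. Definition~\ref{def:taut} is the case of groups acting on themselves by left translation.

\begin{lemma}[taut $\Rightarrow$ isometric]\label{lem:isometric}
Let $I$ be a non-empty set, and let $G$ act on the first factor of $G\times I$. If $(\Gamma,X)$ is an $n$-taut extension of $(G,G\times I)$, then $G$ is $n$-taut in $\Gamma$. Moreover, if $G$ is $n$-taut in $\Gamma$ and $m\geq n$, then restriction is onto on $H^m_b(-;E)$, and $H_m(G;\R)\to H_m(\Gamma;\R)$ preserves the seminorm.
\end{lemma}

\begin{proof}
Given an invariant cocycle on $G$, pull it back to $G\times I$, extend it to $X$, and pull the result back to $\Gamma$ along the orbit map of a point $(1,i)$. This yields an extension of the same norm. The remaining claims follow from \eqref{eq:duality} and the sentence preceding it, because homomorphisms do not increase the seminorm.
\end{proof}

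\begin{rem}[Degree two]\label{rem:optimal}
Let $G$ be the free product of countably infinitely many copies of the genus two surface group. Retracting to the factors shows that the $\ell^1$-seminorm is a norm on the infinite-dimensional space $H_2(G;\R)$. So $G$ is not $2$-taut in any finitely presented group.
\end{rem}

\subsection{Recursive presentations}

A group is \emph{recursively presented} if it has a presentation with generators indexed by $\N$, or by a finite set, and a recursively enumerable set of relators. A subgroup generated by a computable sequence of words is again recursively presented, on that sequence. We use two classical results; see also \cite[Sections IV.3 and IV.7]{LS}.

\begin{thm}[embedding theorems \cite{HNN,Higman}]\label{thm:higman}
We have the following.
\begin{enumerate}
\item Every recursively presented group embeds in a finitely generated recursively presented group, so that the images of the generators are given by a computable sequence of words.
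\item Every finitely generated recursively presented group embeds in a finitely presented group.
\end{enumerate}
\end{thm}

If $\Lambda$ is recursively presented, $H\leq\Lambda$ is generated by a computable sequence of words, and $H\leq L$ is as in (1), then the obvious presentation of $\Lambda*_HL$ is recursive.

\subsection{A computable simplicial volume}

A real number $r$ is \emph{computable} if $r$ and $-r$ are right-computable. The product of a right-computable number with a positive computable number is right-computable, and so is their quotient.

\begin{lemma}[hyperbolic manifolds]\label{lem:computable}
For every $d\geq2$ there is an oriented closed connected hyperbolic $d$-manifold $M$ such that $\|M\|$ is positive and computable.
\end{lemma}

\begin{proof}
Take $M$ arithmetic \cite{Borel}, so that its holonomy has real algebraic entries. By the theorem of Gromov and Thurston \cite[Chapter 8]{Frigerio} and \cite{HM}, we have $\|M\|=\vol(M)/v_d$, where $v_d$ is the volume of the regular ideal simplex.

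In the Klein model, straight simplices are Euclidean and the volume density is $(1-|x|^2)^{-(d+1)/2}$. Straighten an integral fundamental cycle whose vertices lie in the orbit of the origin. This expresses $\vol(M)$ as a finite signed sum of integrals of the density over compact simplices with algebraic vertices. So $\vol(M)$ is computable.

The number $v_d$ is the integral of the density over an inscribed regular simplex. On that simplex, $1-|x|^2$ is at least half the distance from $x$ to the nearest vertex. Hence the $\varepsilon$-neighbourhood of the vertices contributes at most $C\varepsilon^{(d-1)/2}$, for a constant $C$. So $v_d$ is computable too.
\end{proof}

\section{Gluing cocycles}\label{sec:gluing}

In this section $m\geq n\geq2$, and cocycles take values in a fixed Banach space $E$.

\subsection{Trees of sets}

We begin with two sets. The following is the argument of \cite{DEW}, written for cocycles.

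\begin{lemma}[gluing two cocycles]\label{lem:two}
Let $X=X'\cup X''$ and $A=X'\cap X''$, with $1\leq|A|\leq n$. Choose $p,q\in A$, distinct unless $|A|=1$. Let $\pi'\colon X\to X'$ be the retraction sending $X\setminus X'$ to $p$, and let $\pi''\colon X\to X''$ be the retraction sending $X\setminus X''$ to $q$. If $c'$ and $c''$ are $m$-cocycles on $X'$ and $X''$, then
\[
c=(\pi')^*c'+(\pi'')^*c''
\]
is an $m$-cocycle on $X$ extending both, and $\|c\|=\max\{\|c'\|,\|c''\|\}$.
\end{lemma}

\begin{proof}
Both summands are cocycles. The set $\pi''(X')=A$ has fewer than $m+1$ points, so the second summand vanishes on tuples in $X'$. Thus $c$ extends $c'$, and likewise $c''$.

Suppose that both summands are non-zero on some $(m+1)$-tuple. Then its entries are distinct, at most one lies in $(\pi')^{-1}(p)$, and at most one lies in $(\pi'')^{-1}(q)$. All other entries lie in $A\setminus\{p,q\}$. Therefore
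\[
m+1\leq2+|A\setminus\{p,q\}|=\max\{|A|,2\}\leq n,
\]
which is absurd. So on each tuple at most one summand is non-zero.
\end{proof}

We write $c'\star c''$ for the average of these cocycles over all allowed pairs $(p,q)$. It still extends $c'$ and $c''$, with the same norm, and $c'\star c''=c''\star c'$.

\begin{defi}[tree of sets]
An \emph{$n$-tree of sets} consists of a tree $T$ and a set $X$ covered by subsets $X_v$, indexed by the vertices of $T$, such that:
\begin{enumerate}
\item for every $x\in X$, the vertices $v$ with $x\in X_v$ form a subtree;
\item $1\leq|X_v\cap X_w|\leq n$ whenever $v$ and $w$ are adjacent.
\end{enumerate}
\end{defi}

\begin{prop}[gluing along a tree]\label{prop:tree}
Let $(T,X)$ be an $n$-tree of sets, and for each vertex $v$ let $c_v$ be an $m$-cocycle on $X_v$ with $\|c_v\|\leq C$. Then there is an $m$-cocycle $c$ on $X$ that extends every $c_v$ and has $\|c\|\leq C$.

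If a group $\Gamma$ acts on $T$, $X$ and $E$, with $\gamma X_v=X_{\gamma v}$ and $\gamma\cdot c_v=c_{\gamma v}$ for all $\gamma$ and $v$, then $c$ can be taken $\Gamma$-invariant.
\end{prop}

\begin{proof}
For a finite subtree $S$, put $X_S=\bigcup_{v\in S}X_v$. Given a total order $<$ on the edges of $S$, we define a cocycle $c_{S,<}$ on $X_S$ by induction. If $S$ is a vertex $v$, it is $c_v$. Otherwise, deleting the largest edge $e=\{v,w\}$ splits $S$ into subtrees $S'$ and $S''$. By condition (1) we have $X_{S'}\cap X_{S''}=X_v\cap X_w$, so we may set
\[
c_{S,<}=c_{S',<}\star c_{S'',<}.
\]
Lemma~\ref{lem:two} gives $\|c_{S,<}\|\leq C$.

We claim that $c_{S,<}$ restricts to $c_{S_0,<}$ for every subtree $S_0\subset S$, and argue by induction on the size of $S$. If $e$ is not in $S_0$, then $S_0$ lies in one of the two parts, say $S'$. The claim follows because $c_{S,<}$ extends $c_{S',<}$. If $e$ is in $S_0$, then it is the largest edge of $S_0$, and splits it into $S_0\cap S'$ and $S_0\cap S''$. For each pair $(p,q)$, the two retractions of $X_S$ restrict to the two retractions of $X_{S_0}$. The claim follows from the induction hypothesis for $S'$ and $S''$.

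Let $c_S$ be the average of $c_{S,<}$ over all total orders. A uniformly random order on the edges of $S$ induces a uniformly random order on those of $S_0$, so $c_S$ restricts to $c_{S_0}$. Every finite subset of $X$ lies in some $X_S$. Hence the $c_S$ define a cocycle $c$ on $X$, which extends each $c_v$ and has norm at most $C$. No choices were made, so in the presence of an action we have $\gamma\cdot c_S=c_{\gamma S}$, and $c$ is invariant.
\end{proof}

\subsection{Enlarging an action}

The next proposition is the form in which gluing will be used. Note that the groups $H$ and $L$ are not assumed to be amenable or boundedly acyclic.

\begin{prop}[two taut extensions]\label{prop:moves}
Let $\Lambda$ act on a set $X$.
\begin{enumerate}
\item Let $H\leq\Lambda$ fix pointwise a set $A\subset X$ with $1\leq|A|\leq n$, and let $L$ be any group containing $H$. Then there is an $n$-taut extension $(\Lambda*_HL,X')$ of $(\Lambda,X)$ in which $L$ fixes $A$ pointwise.
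\item Let $\varphi_j\colon A_j\to X$, for $j\in J$, be injective maps defined on subsets $A_j\subset X$ with $1\leq|A_j|\leq n$. Let $F$ be free on $\{t_j\}_{j\in J}$. Then there is an $n$-taut extension $(\Lambda*F,X')$ of $(\Lambda,X)$ in which $t_j$ agrees with $\varphi_j$ on $A_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda'$ be the larger group and $T$ its Bass--Serre tree.

\emph{Ad (1).} The vertex set of $T$ is $\Lambda'/\Lambda\sqcup\Lambda'/L$, and the edge $\gamma H$ joins $\gamma\Lambda$ to $\gamma L$. Let $L$ act trivially on $A$. The set $(\Lambda'\times_\Lambda X)\sqcup(\Lambda'\times_LA)$ fibres over the vertex set. For all $\gamma\in\Lambda'$ and $a\in A$, identify the point $[\gamma,a]$ of the first part with the point $[\gamma,a]$ of the second. These two points depend only on $a$ and on the edge $\gamma H$, since $H$ fixes $a$.

\emph{Ad (2).} The vertex set of $T$ is $\Lambda'/\Lambda$, and each pair $(\gamma,j)\in\Lambda'\times J$ is an edge joining $\gamma\Lambda$ to $\gamma t_j\Lambda$. In $\Lambda'\times_\Lambda X$, identify $[\gamma t_j,a]$ with $[\gamma,\varphi_j(a)]$ for all $\gamma$, $j$ and $a\in A_j$.

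In both cases let $X'$ be the quotient $\Lambda'$-set. Along each edge we have glued two fibres by a bijection between non-empty subsets with at most $n$ points. A shortest chain of identifications between two points therefore never backtracks, so it follows a geodesic of $T$. Consequently each fibre embeds in $X'$, adjacent fibres meet exactly in the glued subset, and the fibres form an $n$-tree of sets. We identify $X$ with the fibre over the vertex $\Lambda$. By construction $L$, respectively $t_j$, acts as required.

Let $c$ be a $\Lambda$-invariant $m$-cocycle on $X$ with values in a Banach $\Lambda'$-module. Put $\gamma\cdot c$ on the fibre over $\gamma\Lambda$, and in case (1) put zero on the remaining fibres. Proposition~\ref{prop:tree} provides the extension.
\end{proof}

\section{Taut embeddings and finite presentability}\label{sec:embedding}

\subsection{Generating by stabilisers}

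We first embed a given group tautly in a group that is generated by subgroups with fixed points.

\begin{setup}[a simplex of subgroups]\label{setup}
Let $G$ be a group and $n\geq2$.
\begin{itemize}
\item Let $X_0=G\times\{1,\dots,n\}$ and $x_i=(1,i)$.
\item Let $G$ act diagonally on $G^n$, and write $\one=(1,\dots,1)$. Let $J$ be the set of $\sigma\in G^n\setminus\{\one\}$ with $\sigma_1=1$. Let $\Lambda_1$ be the free product of $G$ with the free group on $\{t_\sigma\}_{\sigma\in J}$.
\item Define $t\colon G^n\to\Lambda_1$ by $t(g\one)=g$ and $t(g\sigma)=gt_\sigma$, for $g\in G$ and $\sigma\in J$. Proposition~\ref{prop:moves}(2) gives an $n$-taut extension $(\Lambda_1,X_1)$ of $(G,X_0)$ such that
\[
t(\sigma)x_i=\sigma_ix_i\qquad\text{for all }\sigma\in G^n\text{ and all }i.
\]
\item Put $u(\sigma,\tau)=t(\sigma)^{-1}t(\tau)$. For $\varnothing\neq I\subset\{1,\dots,n\}$, let
\[
U_I=\langle\, u(\sigma,\tau) : \sigma_i=\tau_i\text{ for all }i\in I\,\rangle.
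\]
\end{itemize}
\end{setup}

We abbreviate $U_{\{i\}}$ and $U_{\{i,j\}}$ to $U_i$ and $U_{ij}$.

\begin{lemma}[the groups $U_I$]\label{lem:setup}
In Setup~\ref{setup} the following hold.
\begin{enumerate}
\item The group $U_I$ fixes $x_i$ for every $i\in I$.
\item The groups $U_1,\dots,U_n$ generate $\Lambda_1$. If $n=3$ and $\{i,j,k\}=\{1,2,3\}$, then $U_i=\langle U_{ij},U_{ik}\rangle$.
\item If $G$ is recursively presented, then $\Lambda_1$ has a recursive presentation in which every $U_I$ is generated by a computable sequence of words.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\sigma_i=\tau_i$, then $t(\sigma)x_i=t(\tau)x_i$, which gives (1). For (2), note that $\Lambda_1$ is generated by the elements $t(\sigma)=u(\one,\sigma)$. Both claims follow from the identity $u(\sigma,\tau)u(\tau,\rho)=u(\sigma,\rho)$, by changing one coordinate at a time.

For (3), add to a presentation of $G$ one generator $t_w$ for every $n$-tuple $w$ of words. Impose $t_w=1$ for the tuple of empty words. Impose $t_{w'}=vt_w$ whenever $v$ is a word such that $w'_i=vw_i$ holds in $G$ for all $i$. These relations are recursively enumerable and they present $\Lambda_1$. The group $U_I$ is generated by the words $t_w^{-1}t_{w'}$ for which $w_i$ and $w_i'$ are the same word for all $i\in I$.
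\end{proof}

\subsection{The embedding theorem}\label{ss:construction}

Let $G$ be recursively presented, and apply Setup~\ref{setup} with $n=3$. We enlarge $\Lambda_1$ in two rounds.

First, use Theorem~\ref{thm:higman}(1) to embed each of the three groups $U_{ij}$ in a finitely generated recursively presented group $L_{ij}=L_{ji}$. Set
\[
\Lambda_2=\big((\Lambda_1*_{U_{12}}L_{12})*_{U_{13}}L_{13}\big)*_{U_{23}}L_{23}.
\]
This group is recursively presented. Three applications of Proposition~\ref{prop:moves}(1) give a $3$-taut extension $(\Lambda_2,X_2)$ of $(\Lambda_1,X_1)$ in which $L_{ij}$ fixes $x_i$ and $x_j$.

Second, for $\{i,j,k\}=\{1,2,3\}$ let $V_i=\langle L_{ij},L_{ik}\rangle\leq\Lambda_2$. This group fixes $x_i$ and contains $U_i$. It is finitely generated and recursively presented, so by Theorem~\ref{thm:higman}(2) it embeds in a finitely presented group $K_i$. Set
\[
\Lambda_3=\big((\Lambda_2*_{V_1}K_1)*_{V_2}K_2\big)*_{V_3}K_3.
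\]
Again Proposition~\ref{prop:moves}(1) gives a $3$-taut extension $(\Lambda_3,X_3)$ of $(\Lambda_2,X_2)$.

\begin{prop}[finite presentability]\label{prop:fp}
The group $\Lambda_3$ is finitely presented.
\end{prop}

Before proving this, we deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By transitivity and Lemma~\ref{lem:isometric}, $G$ is $3$-taut in $\Lambda_3$. So every recursively presented group is $3$-taut in some finitely presented group.

Let $W$ be the free product of the groups given by all finite presentations. Each factor is $3$-taut in $W$, by Proposition~\ref{prop:moves}(1) with $H$ trivial and $A$ a point. The group $W$ is recursively presented, so it is $3$-taut in a finitely presented group $\Gamma$. By transitivity, $\Gamma$ has the required property.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fp}}

Let $P$ be the quotient of $K_1*K_2*K_3$ obtained by identifying, for each pair $\{i,j\}$, the copies of $L_{ij}$ in $K_i$ and $K_j$. It is finitely presented, because the $L_{ij}$ are finitely generated. Write $f_i\colon K_i\to P$ for the canonical maps. The natural homomorphism $P\to\Lambda_3$ is onto by Lemma~\ref{lem:setup}(2). To show that it is injective, it suffices to construct a homomorphism $f\colon\Lambda_3\to P$ that restricts to $f_i$ on each $K_i$.

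A \emph{plane} is a subset of $G^3$ obtained by fixing one coordinate. If $\sigma$ and $\tau$ lie in a common plane, say $\sigma_i=\tau_i$, put
\[
\hat u(\sigma,\tau)=f_i(u(\sigma,\tau)).
\]
If also $\sigma_j=\tau_j$, then $u(\sigma,\tau)\in L_{ij}$, so this does not depend on the choice of $i$. The function $\hat u$ is invariant under the diagonal action of $G$, and
\begin{equation}\label{eq:plane}
\hat u(\sigma,\tau)\,\hat u(\tau,\rho)=\hat u(\sigma,\rho)\qquad\text{if $\sigma,\tau,\rho$ lie in one plane.}
\end{equation}
For the next computation we write $abc$ for the triple $(a,b,c)$. Define
\[
\hat t(abc)=\hat u(\one,a11)\,\hat u(a11,ab1)\,\hat u(ab1,abc).
\]
By \eqref{eq:plane}, this has the two shorter expressions
\[
\hat t(abc)=\hat u(\one,a11)\,\hat u(a11,abc)=\hat u(\one,ab1)\,\hat u(ab1,abc).
\]
We claim that
\begin{equation}\label{eq:increment}
\hat t(\sigma)\,\hat u(\sigma,\tau)=\hat t(\tau)\qquad\text{if $\sigma,\tau$ lie in one plane.}
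\end{equation}
If $\sigma_1=\tau_1$, this follows from the first expression. If $\sigma=abc$ and $\tau=a'bc$, use the second expression. Applying \eqref{eq:plane} in the plane with second coordinate $b$, and then in the plane with third coordinate $1$, we get
\begin{align*}
\hat t(abc)\,\hat u(abc,a'bc)&=\hat u(\one,ab1)\,\hat u(ab1,a'b1)\,\hat u(a'b1,a'bc)\\
&=\hat u(\one,a'b1)\,\hat u(a'b1,a'bc)=\hat t(a'bc).
\end{align*}
Within a plane, any two points are joined by steps of these two kinds, so \eqref{eq:increment} follows from \eqref{eq:plane}.

Fix $g\in G$. The functions $\sigma\mapsto\hat t(g\sigma)$ and $\sigma\mapsto\hat t(g\one)\hat t(\sigma)$ agree at $\one$. Both satisfy \eqref{eq:increment} in place of $\hat t$, so they agree everywhere. In particular, $g\mapsto\hat t(g\one)$ is a homomorphism $G\to P$. Together with $t_\sigma\mapsto\hat t(\sigma)$ it defines a homomorphism $f\colon\Lambda_1\to P$ such that $f(t(\sigma))=\hat t(\sigma)$ for all $\sigma\in G^3$.

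By \eqref{eq:increment}, $f$ agrees with $f_i$ on $U_i$. So $f$ extends to $\Lambda_2$, by $f_i=f_j$ on $L_{ij}$. This extension agrees with $f_i$ on $V_i$. So it extends to $\Lambda_3$, by $f_i$ on $K_i$. \qed

\subsection{Two variations}

The same method gives two further embeddings that we will need.

\begin{prop}[finite generation]\label{prop:fg}
Every recursively presented group is $2$-taut in a finitely generated recursively presented group.
\end{prop}

\begin{proof}
Use Setup~\ref{setup} with $n=2$, and embed $U_i$ in a group $L_i$ as in Theorem~\ref{thm:higman}(1). The group $(\Lambda_1*_{U_1}L_1)*_{U_2}L_2$ is recursively presented, and is generated by $L_1$ and $L_2$. Tautness follows from Proposition~\ref{prop:moves}(1) and Lemma~\ref{lem:isometric}.
\end{proof}

\begin{prop}[killing lower homology]\label{prop:kill}
Let $n\geq2$. Every group $G$ is $n$-taut in a group $\Lambda$ such that $H_k(G;\R)\to H_k(\Lambda;\R)$ is zero for $0<k<n$.
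\end{prop}

\begin{proof}
Start from Setup~\ref{setup}, and run through the non-empty subsets $I\subset\{1,\dots,n\}$ in order of non-increasing size. At the step $I$, consider the subgroup of the current group generated by $U_I$ and by the previously constructed groups $L_{I'}$ with $I'\supsetneq I$. It fixes $x_i$ for all $i\in I$. Embed it in an acyclic group $L_I$, which is possible for any group \cite{KT,BDH}, and amalgamate using Proposition~\ref{prop:moves}(1) with $A=\{x_i:i\in I\}$. We end with a group $\Lambda$ in which $G$ is $n$-taut, and with acyclic subgroups $L_I\geq U_I$ such that $L_{I'}\leq L_I$ whenever $I\subset I'$.

Let $Y$ be the join of $n$ copies of the discrete set $G$. Its simplices of type $I$ are the elements of $G^I$. Let $Z$ be the $\Delta$-complex whose simplices of type $I$ are the cosets in $\Lambda/L_I$, with the projections as face maps. Since $U_I\leq L_I$, the formula
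\[
(\sigma_i)_{i\in I}\longmapsto t(\sigma)L_I\qquad(\sigma\in G^n)
\]
gives a well-defined $G$-equivariant simplicial map $Y\to Z$.

We use equivariant homology with real coefficients \cite[Section VII.7]{Brown82}. The complex $Y$ is $(n-2)$-connected, so $H_k^G(Y)\to H_k(G)$ is onto for $k<n$. The composition $H_k^G(Y)\to H_k(G)\to H_k(\Lambda)$ factors through $H_k^\Lambda(Z)$. The stabiliser of each simplex of $Z$ is acyclic and fixes it pointwise, so $H_k^\Lambda(Z)\cong H_k(\Lambda\backslash Z)$. This vanishes for $k>0$, because $\Lambda\backslash Z$ is a simplex.
\end{proof}

\section{Wreath products}\label{sec:wreath}

We now produce recursively presented groups carrying classes of prescribed seminorm.

\subsection{Scaling a class}

For a group $P$ and integers $1\leq a\leq b$, let
\[
\iota_a\colon P\to P\wr\Z/b=P^b\rtimes\Z/b,\qquad g\mapsto(\underbrace{g,\dots,g}_{a},1,\dots,1).
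\]

\begin{lemma}[partial diagonals]\label{lem:scale}
Let $d\geq2$, and let $f\colon G\to P$ be a homomorphism inducing zero on $H_k(-;\R)$ for $0<k<d$. Let $\alpha\in H_d(G;\R)$ and $\beta=f_*\alpha$. Then
\[
\|(\iota_a)_*\beta\|_1=\frac ab\,\|\beta\|_1.
\]
\end{lemma}

\begin{proof}
By the K\"unneth formula, the image of $\alpha$ under the diagonal $G\to G^a$ is the sum of the $a$ coordinate copies of $\alpha$ and of cross products having a factor of degree strictly between $0$ and $d$. The map $f^a\colon G^a\to P^a$ kills the cross products. The coordinate copies of $P$ are conjugate in $P\wr\Z/b$. Therefore $(\iota_a)_*\beta=a\,(\iota_1)_*\beta$ for every $a$, and it suffices to treat the case $a=b$.

Certainly $\|(\iota_b)_*\beta\|_1\leq\|\beta\|_1$. The transfer to the normal subgroup $P^b$ has norm at most $b$. Since the cyclic shift fixes the diagonal $\Delta\colon P\to P^b$, the transfer sends $(\iota_b)_*\beta$ to $b\,\Delta_*\beta$. Projecting to one factor gives $b\|\beta\|_1\leq b\|(\iota_b)_*\beta\|_1$.
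\end{proof}

\subsection{Towers of wreath products}

Iterating Lemma~\ref{lem:scale} gives all right-computable values.

\begin{prop}[prescribed seminorms]\label{prop:tower}
For every $d\geq2$ there is a recursively presented group $Q_d$ with the following property. Each right-computable $r\geq0$ is the seminorm of a class in $H_d(Q_d;\Z)$ that is represented by a map from an oriented closed smooth $d$-manifold.
\end{prop}

\begin{proof}
Let $M$ be as in Lemma~\ref{lem:computable}, let $G=\pi_1(M)$, and let $G\leq\Lambda$ be given by Proposition~\ref{prop:kill} with $n=d$. Write $\Lambda$ as a direct limit of finitely presented groups. The group $G$ is finitely presented and has finite-dimensional real homology, and homology commutes with direct limits. Hence the inclusion factors as
\[
G\xrightarrow{\ f\ }P_0\longrightarrow\Lambda,
\]
where $P_0$ is finitely presented and $f$ induces zero on $H_k(-;\R)$ for $0<k<d$. The composition preserves the seminorm in degree $d$, so $\|f_*[M]\|_1=\|M\|$.

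Let $1=s_0\geq s_1\geq\cdots$ be a computable sequence of positive rationals, with limit $s$. Write $s_{j+1}/s_j=a_j/b_j$ in lowest terms. Put $P_{j+1}=P_j\wr\Z/b_j$, and embed $P_j$ in it by $\iota_{a_j}$. Each map $G\to P_j$ factors through $f$, so Lemma~\ref{lem:scale} applies at every step. Thus the image of $[M]$ in $P_j$ has seminorm $s_j\|M\|$. Every chain in the union $P_\infty=\bigcup_jP_j$ is supported in some $P_j$, so the image of $[M]$ in $P_\infty$ has seminorm $s\|M\|$.

A finite presentation $\langle S\mid R\rangle$ of $P_j$ yields the finite presentation
\[
\big\langle S,y\ \big|\ R,\ y^{b_j},\ [x,y^ix'y^{-i}]\ \text{ for }x,x'\in S,\ 0<i<b_j\big\rangle
\]
of $P_{j+1}$, and $\iota_{a_j}$ is given by explicit words. So $P_\infty$ has a recursive presentation, which depends computably on an algorithm for the sequence $(s_j)$.

Fix an effective list, indexed by $e\in\N$, of all algorithms that enumerate positive rationals. Let $s_{e,j}$ be the minimum of $1$ and of the numbers produced by algorithm $e$ within $j$ steps. This double sequence is computable, and every right-computable $s\in[0,1]$ equals $\lim_js_{e,j}$ for some $e$. Let $Q_d$ be the free product over all $e$ of the corresponding groups $P_\infty$. It is recursively presented. Each factor is a retract, so its inclusion preserves seminorms.

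Given $r$, choose a positive integer $\ell$ with $s=r/(\ell\|M\|)\leq1$. The number $s$ is right-computable, because $\|M\|$ is computable. Mapping $\ell$ copies of $M$ to the corresponding factor gives a class of seminorm $r$.
\end{proof}

\begin{rem}[Commuting cyclic conjugates]
For $s_j=2^{-j}$, each $P_j$ commutes with its conjugate by an involution of $P_{j+1}$. Then $P_\infty$ has commuting cyclic conjugates, and is boundedly acyclic by \cite{CFFLM}. The towers with $s>0$ interpolate between this situation and the original group.
\end{rem}

\section{Applications}\label{sec:applications}

\subsection{Simplicial volume}

The passage from homology classes to manifolds is a standard surgery argument, also used in \cite{HL1}.

\begin{proof}[Proof of Theorem~\ref{thm:sv}]
All simplicial volumes are right-computable \cite{HL2}. For the converse, let $\Gamma$ be the group of Theorem~\ref{thm:main}, let $d\geq4$ and let $r\geq0$ be right-computable. The group $Q_d$ has a $3$-taut copy in $\Gamma$. By Proposition~\ref{prop:tower} and Lemma~\ref{lem:isometric}, there are an oriented closed smooth $d$-manifold $M'$ and a map $M'\to B\Gamma$ representing a class $\alpha$ with $\|\alpha\|_1=r$.

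Add to $M'$ a copy of $-M'$ and a representative of the given bordism class, both mapped to a point. Take the connected sum of all components, and of one copy of $S^1\times S^{d-1}$ for each element of a finite generating set of $\Gamma$. We obtain a connected manifold $N'$ in the given bordism class, and a map $N'\to B\Gamma$ that represents $\alpha$ and is onto on fundamental groups.

Since $\Gamma$ is finitely presented, the kernel of $\pi_1(N')\to\Gamma$ is normally generated by finitely many elements. Represent them by disjoint embedded circles. These have trivial normal bundles, because $N'$ is oriented. Let $N$ be the result of surgery on them. The map to $B\Gamma$ extends over the trace of the surgery, so the resulting map $N\to B\Gamma$ represents $\alpha$. As $d\geq4$, it is an isomorphism on fundamental groups. Such a map preserves the $\ell^1$-seminorm by Gromov's Mapping Theorem \cite{Gromov}, so $\|N\|=\|\alpha\|_1=r$.
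\end{proof}

Our manifolds are not aspherical, and the method gives no information on the following problem.

\begin{question}
Which numbers are simplicial volumes of oriented closed aspherical $d$-manifolds, for a given $d\geq4$?
\end{question}

\subsection{Stable commutator length}

For $g\in[G,G]$, let $\mathrm{cl}_G(g)$ be the least number of commutators with product $g$, and let $\scl_G(g)=\lim_k\mathrm{cl}_G(g^k)/k$. The \emph{defect} of a quasimorphism $\varphi\colon G\to\R$ is $D(\varphi)=\sup_{g,h}|\varphi(g)+\varphi(h)-\varphi(gh)|$. We use three standard facts.
\begin{enumerate}
\item Bavard duality \cite{Bavard}: $\scl_G(g)$ is the supremum of $\varphi(g)/(2D(\varphi))$ over all homogeneous quasimorphisms of non-zero defect, and is $0$ if there are none.
\item The homogenisation $g\mapsto\lim_k\varphi(g^k)/k$ of a quasimorphism $\varphi$ has defect at most $2D(\varphi)$ \cite[Chapter 2]{Calegari}.
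\item For $\alpha\in H_2(G;\Z)$, we have $\|\alpha\|_1=4\lim_k\genus(k\alpha)/k$, where $\genus(\cdot)$ is the least genus of a closed connected oriented surface representing a class \cite{BG}.
\end{enumerate}

In degree $2$ we cannot glue along three points. Instead we use the fact that homogeneous quasimorphisms are invariant under conjugation, which lets us make the whole group $G$ into a point stabiliser.

\begin{prop}[from seminorms to commutators]\label{prop:scl}
Let $G$ be finitely generated and recursively presented. Then there is a finitely presented group $\Gamma$ such that, for every $\alpha\in H_2(G;\Z)$, some $\gamma\in[\Gamma,\Gamma]$ has $\scl_\Gamma(\gamma)=\|\alpha\|_1/8$.
\end{prop}

\begin{proof}
Write $G=F/R$ with $F$ free on a finite set $S$. Let $\tilde G=F/[F,R]$, with central subgroup $C=R/[F,R]$. By Hopf's formula, $\alpha$ corresponds to an element $z\in C\cap[\tilde G,\tilde G]$. Moreover, $z^k$ is a product of $h$ commutators in $\tilde G$ if and only if $k\alpha$ is represented by a surface of genus $h$. By fact (3),
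\begin{equation}\label{eq:central}
\scl_{\tilde G}(z)=\|\alpha\|_1/4.
\end{equation}

Let $\Lambda$ be the quotient of $F\times F$ by the normal closure of $\{(w,w):w\in R\}$. This normal closure contains $[F,R]\times[F,R]$, because $[(x,1),(w,w)]=([x,w],1)$, and similarly in the second factor. Hence
\[
\Lambda=(\tilde G\times\tilde G)/\{(w,w):w\in C\},
\]
and the image of the diagonal in $\Lambda$ is a copy of $G$. Embed $G$ in a finitely presented group $K$, and set $\Gamma=\Lambda*_GK$. This is the quotient of $(F\times F)*K$ by the relations $(s,s)=s$ for $s\in S$, since the relators in $R$ hold in $K$. So $\Gamma$ is finitely presented. Let $\gamma=(z,1)\in[\Gamma,\Gamma]$. By \eqref{eq:central}, it remains to show that $\scl_\Gamma(\gamma)=\scl_{\tilde G}(z)/2$.

\emph{Upper bound.} In $\Lambda$ we have $\gamma^{2k}=(z^k,z^{-k})$. If $z^k$ is a product of $h$ commutators in $\tilde G$, then so is $z^{-k}$, and therefore so is $(z^k,z^{-k})$ in $\tilde G\times\tilde G$. Thus $\scl_\Gamma(\gamma)\leq\scl_{\tilde G}(z)/2$.

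\emph{Lower bound.} Let $\varphi$ be a homogeneous quasimorphism on $\tilde G$ with defect $D>0$. The group $\Lambda$ acts on $X=\tilde G$ by $(a,b)\cdot x=axb^{-1}$, and the diagonal copy of $G$ fixes the point $o=1$. The function $\theta(x,y)=\varphi(x^{-1}y)$ is antisymmetric and $\Lambda$-invariant, and $|\delta\theta|\leq D$.

Let $(T,X')$ be the tree of sets for $\Gamma$ built in the proof of Proposition~\ref{prop:moves}(1), with $A=\{o\}$. Adjacent fibres meet in one point. For each vertex $v$, let $\pi_v\colon X'\to X_v$ be the retraction that sends all fibres beyond an edge at $v$ to the gluing point of that edge. Let $\theta_v$ be the translate of $\theta$ if $v\in\Gamma/\Lambda$, and zero if $v\in\Gamma/K$. Define
\[
\Theta(x,y)=\sum_v\theta_v(\pi_vx,\pi_vy).
\]
If $x\in X_a$ and $y\in X_b$, then $\pi_vx=\pi_vy$ unless $v$ lies on the geodesic $[a,b]$. So the sum is finite, and $\Theta$ is a $\Gamma$-invariant extension of $\theta$. Given three points in fibres $X_a,X_b,X_c$, the map $\pi_v$ identifies two of them unless $v$ is the median of $a,b,c$. So at most one vertex contributes to $\delta\Theta$, and $|\delta\Theta|\leq D$.

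It follows that $\Phi(g)=\Theta(o,go)$ is a quasimorphism on $\Gamma$ of defect at most $D$, with $\Phi(\gamma^k)=k\varphi(z)$. By facts (1) and (2), $\scl_\Gamma(\gamma)\geq\varphi(z)/(4D)$. Taking the supremum over $\varphi$ gives $\scl_\Gamma(\gamma)\geq\scl_{\tilde G}(z)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scl}]
Stable commutator lengths in recursively presented groups are right-computable \cite{Heuer}. For the converse, use Proposition~\ref{prop:fg} to make $Q_2$ a $2$-taut subgroup of a finitely generated recursively presented group $G$. If $r\geq0$ is right-computable, then by Proposition~\ref{prop:tower} and Lemma~\ref{lem:isometric} there is a class in $H_2(G;\Z)$ of seminorm $8r$. The group $\Gamma$ that Proposition~\ref{prop:scl} associates to $G$ therefore has an element of stable commutator length $r$.
\end{proof}

Unlike Theorem~\ref{thm:main}, this argument does not provide an isometric embedding of a given group.

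\begin{question}
Does every finitely generated recursively presented group embed in a finitely presented group by a map that preserves stable commutator length?
\end{question}

\end{document}
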